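\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Explicit bounds for mass-critical NLS]{Explicit spacetime bounds for the mass-critical\\ nonlinear Schr\"odinger and Hartree equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove spacetime bounds, exponential in a power of the mass, for all $L^2$ solutions to the defocusing mass-critical nonlinear Schr\"odinger equation in dimensions $d=1,2$. The argument is direct and uses no concentration compactness. It also gives global well-posedness and scattering, with the same bound and without symmetry, for the defocusing mass-critical Hartree equation in every dimension $d\geq3$.
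\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of large solutions to the defocusing equation
\begin{equation}\label{NLS}
\begin{cases}
i\partial_t u+\Delta u=|u|^{\frac4d}u\\
u(0,x)=u_0(x)\in L^2(\R^d).
\end{cases}
\end{equation}
The equation is called \emph{mass-critical} because the conserved mass $M(u)=\int|u|^2\,dx$ is unchanged by the rescaling $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$, which maps solutions to solutions. The Galilean boosts, which translate a solution in frequency, preserve the mass as well.

The qualitative theory of \eqref{NLS} was completed by Dodson \cite{D3,D1,D2}.

\begin{theorem}[Dodson]\label{T:Dodson}
Every $u_0\in L^2(\R^d)$ gives rise to a global solution to \eqref{NLS}. This solution scatters in both time directions, and
\begin{equation}\label{S bound}
\|u\|_{L^{\frac{2(d+2)}d}_{t,x}(\R\times\R^d)}\leq C\bigl(M(u_0)\bigr).
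\end{equation}
\end{theorem}

The finer information available about large solutions rests on \eqref{S bound}. For instance, Fan, Killip, Visan, and Zhao \cite{FKVZ} deduced from it the nonlinear dispersive estimate
\begin{equation}\label{disp}
\|u(t)\|_{L^r_x}\leq C\bigl(M(u_0)\bigr)\,|t|^{-d(\frac12-\frac1r)}\|u_0\|_{L^{r'}_x}
\end{equation}
for $d\leq3$ and $0<d(\frac12-\frac1r)<1$. However, Theorem~\ref{T:Dodson} is proved by extracting a minimal counterexample through compactness and then excluding it. This gives no estimate for the constant in \eqref{S bound}, and therefore none for the constant in \eqref{disp}.

Our main result is an explicit bound for the quintic equation on the line and the cubic equation in the plane.

\begin{theorem}\label{T:main}
Let $d\in\{1,2\}$. There is an absolute constant $C$ such that for every $u_0\in L^2(\R^d)$, the solution to \eqref{NLS} is global and obeys
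\begin{equation}\label{main bound}
\|u\|_{L^{\frac{2(d+2)}d}_{t,x}(\R\times\R^d)}\leq\exp\bigl\{\bigl(2+M(u_0)\bigr)^C\bigr\}.
\end{equation}
\end{theorem}

Theorem~\ref{T:Dodson} is not used in the argument, so we also obtain a short new proof of the main results of \cite{D1,D2}. As a consequence of \eqref{main bound}, the dispersive estimate becomes effective.

\begin{theorem}\label{T:decay}
Let $d=1$ and $2<r\leq\infty$, or $d=2$ and $2<r<\infty$. Then \eqref{disp} holds for all $u_0\in L^2\cap L^{r'}$ with the constant $\exp\exp\{C_r(2+M(u_0))^C\}$.
\end{theorem}

In higher dimensions, our method applies to the cubic mass-critical model, which is the Hartree equation
\begin{equation}\label{H}
i\partial_tu+\Delta u=\bigl(|x|^{-2}*|u|^2\bigr)u .
\end{equation}

\begin{theorem}\label{T:Hartree}
Let $d\geq3$. For every $u_0\in L^2(\R^d)$ there is a unique global solution $u\in C_tL^2_x\cap L^4_tL^{2d/(d-1)}_x$ to \eqref{H} with $u(0)=u_0$. It scatters in $L^2$ in both time directions, and
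\[
\|u\|_{L^4_tL_x^{\frac{2d}{d-1}}(\R\times\R^d)}\leq\exp\bigl\{\bigl(2+M(u_0)\bigr)^{C_d}\bigr\}.
\]
\end{theorem}

The proof follows the distribution of mass in frequency space. At any one time, all but polynomially many scales (in terms of the mass) are \emph{gaps}: very few pairs of frequencies differ by that amount. At such a scale the solution consists of narrow, widely separated clusters and a diffuse remainder. Proposition~\ref{P:gap} shows that, as long as nothing happens at larger scales, the clusters stay narrow and obey interaction Morawetz estimates. This holds no matter how large their own spacetime norms are. A gap of any length can therefore be crossed at a fixed cost, and each of the remaining scales costs a controlled subdivision of the time interval.

The main obstacle is that the Morawetz estimate gives little weight to interactions between nearby frequencies. We overcome this in Lemma~\ref{L:light}, which bounds the Strichartz norm on any frequency cube that carries little mass, by an iteration over infinitely many nested cubes.

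Theorem~\ref{T:main} is proved in Section~\ref{S:3} and Theorem~\ref{T:decay} in Section~\ref{S:4}. Section~\ref{S:5} contains the changes needed for \eqref{H}.

We use both the sign of the nonlinearity and the fact that it is multilinear. We do not treat the focusing problem, nor \eqref{NLS} with $d\geq3$. We also have no reason to think that exponential growth is optimal; whether a polynomial bound holds for general data is left open.

\subsection*{Prior work}
The reduction of Theorem~\ref{T:Dodson} to minimal counterexamples is carried out in \cite{TVZ}, and the radial two-dimensional case was settled in \cite{KTV}. For small mass, the optimal constant in \eqref{S bound} is studied in \cite{DMR}. We know of no earlier explicit bound for general data of large mass. The estimate \eqref{disp} has been extended to higher dimensions in \cite{QS}, again with constants inherited from \eqref{S bound}. For \eqref{H}, the large-data $L^2$ result known to us is the radial scattering theorem of Miao, Xu, and Zhao \cite{MXZ}, which is also proved by compactness.

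More is known about the constants in energy-critical problems. Tao obtained exponential bounds for the radial Schr\"odinger equation \cite{Tao1} and for the three-dimensional wave equation \cite{Tao2}. For non-radial Schr\"odinger solutions, the induction on energy in \cite{CKSTT3} is effective, but yields far larger bounds.

Several of our tools are borrowed. Interaction Morawetz estimates originate in \cite{CKSTT2} and were extended to low dimensions in \cite{CGT,PV}; Lemma~\ref{L:Mor} is a version of the bilinear virial identity of Planchon and Vega \cite{PV}. The idea of using such identities to prove long-time Strichartz estimates is Dodson's \cite{D1,D2}. Frequency-localized versions are also central to the small-data theory of Ifrim and Tataru \cite{IT}. Tracking the energy of the low-frequency part of a rough solution goes back to \cite{Bourgain,CKSTT1}.

\section{Notation and preliminary lemmas}\label{S:2}

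Implicit constants in $\lesssim$, and constants denoted $C$, depend only on $d$. Until Section~\ref{S:5} we take $d\in\{1,2\}$ and write
\[
k=\tfrac2d,\qquad q=2k+2,\qquad F(u)=|u|^{2k}u,\qquad S(I)=L^q_{t,x}(I\times\R^d).
\]
We omit the time interval when it is clear. The Strichartz inequality reads
\[
\|f\|_{S}\lesssim\|f(t_0)\|_{L^2}+\|(i\partial_t+\Delta)f\|_{S'},
\]
where $S'$ is the dual Lebesgue space. We set $[f,g]:=\||f|^kg\|_{L^2_{t,x}}$, so that
\begin{equation}\label{Holder}
[f,g]\lesssim\|f\|_S^k\|g\|_S .
\end{equation}

The Fourier transform is unitary, and the \emph{spectrum} of a function is the support of its spatial Fourier transform. Let $\tau_hf(x)=f(x+h)$. An \emph{averaging operator} is an operator $T=\int\tau_h\,d\mu(h)$ with $\mu$ a finite complex measure; $\|T\|$ denotes the total variation of $\mu$.

Fix a smooth radial $\varphi$ with $1_{B(0,1)}\leq\varphi\leq1_{B(0,2)}$. The multiplier $P_{\xi,s}$ with symbol $\varphi((\cdot-\xi)/s)$ is an averaging operator of norm $O(1)$. For an axis-parallel cube $Q$, we write $\Pi_Q$ for the multiplier with symbol $1_Q$; it is bounded on $S$ and $S'$ uniformly in $Q$.

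If a function $f$ on $\R^m$ has spectrum in a ball of radius $\lambda$, then Cauchy--Schwarz applied to a reproducing formula gives the local Bernstein inequality
\begin{equation}\label{Bern}
|f(x)|^2\lesssim\lambda^m\int\la\lambda(x-y)\ra^{-m-3}|f(y)|^2\,dy .
\end{equation}

We need the following form of the Christ--Kiselev lemma \cite{CK}.

\begin{lemma}\label{L:CK}
Suppose $\|\int_Je^{-is\Delta}f(s)\,ds\|_{L^2}\leq\|g\|_{L^2(J)}$ for all intervals $J\subseteq I$. Then for $t_0\in I$,
\[
\Bigl\|\int_{t_0}^te^{i(t-s)\Delta}f(s)\,ds\Bigr\|_{S(I)}\lesssim\|g\|_{L^2(I)}.
\]
\end{lemma}

\begin{proof}
We may assume that $t_0=\inf I$, $g>0$, and $\|g\|_{L^2(I)}=1$. Bisect $I$ repeatedly with respect to the measure $g^2\,dt$. The region $\{s<t\}$ is the essentially disjoint union of the sets $J'\times J''$, where $J',J''$ are the left and right halves produced by one bisection. A pair from generation $m$ contributes a free solution of $L^2$ norm at most $2^{-m/2}$, restricted to $J''$. So generation $m$ contributes $O(2^{m/q-m/2})$, which is summable.
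\end{proof}

The next definition involves a parameter $0<\kappa\leq1$, which will be fixed in Section~\ref{S:3}.

\begin{definition}[Waves]
A \emph{wave} on a compact interval $I$ is a function $f\in C^1_tH^\infty_x$, together with a choice of $\nu\in\{0,1\}$. Its \emph{error} $e$ is defined by
\[
(i\partial_t+\Delta)f=\nu F(f)+e .
\]
We set
\[
\Phi(f):=\sup_{h,\Omega}\Bigl|\iint_{I\times\R^d}\Omega\,e\,\overline{\tau_hf}\,dx\,dt\Bigr|\qtq{and}\cN(f):=\|f\|_{L^\infty_tL^2_x}^2+\Phi(f).
\]
The supremum is over $h\in\R^d$ and measurable $\Omega(t,x)$ with $|\Omega|\leq1$ and spectrum in $\{|\xi|\leq\kappa\}$.
\end{definition}

Taking $\Omega$ independent of $x$, we see that for any $t_0\in I$,
\begin{equation}\label{N}
\cN(f)\leq\|f(t_0)\|_{L^2}^2+3\Phi(f).
\end{equation}
When $\nu=0$, we also have $\Phi(Tf)\leq\|T\|^2\Phi(f)$.

\begin{lemma}[Bilinear Morawetz estimates]\label{L:Mor}
Let $f_1,f_2$ be waves whose spectra lie in a common ball of radius $K\geq\kappa$. Let $g_j=T_jf_j$ with $\|T_j\|\leq1$, and suppose that $g_2$ has spectrum in a ball of radius $\lambda\geq\kappa$. Put $\mathcal B=K\kappa^{-1}\cN(f_1)\cN(f_2)$. Then
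\begin{gather}
\iiint\la\kappa(x-y)\ra^{-2}\bigl|(\nabla_x+\nabla_y)\bigl(g_1(t,x)\overline{g_2(t,y)}\bigr)\bigr|^2\,dx\,dy\,dt\lesssim\mathcal B,\label{M1}\\
\|\nabla(g_1\overline{g_2})\|_{L^2_{t,x}}^2\lesssim\lambda^d\mathcal B\qtq{and}
\bigl\||\nabla|^{\frac{3-d}2}(g_1\overline{g_2})\bigr\|_{L^2_{t,x}}^2\lesssim\lambda\mathcal B.\label{M2}
\end{gather}
If the spectra of $g_1$ and $g_2$ are at distance at least $\delta$ from one another, then
\begin{equation}\label{M3}
[g_2,g_1]^2\lesssim\frac{\lambda^2K}{\kappa\delta^2}\,\cN(f_1)\cN(f_2)^k .
\end{equation}
\end{lemma}

\begin{proof}
By Galilean invariance, we may center the common ball at the origin. Choose an even function $\phi\sim\la\cdot\ra^{-2}$ on $\R$ with spectrum in $[-1,1]$; one is obtained by convolving $\la\cdot\ra^{-2}$ with a suitable non-negative Schwartz function. Let $b(s)=\int_0^{\kappa s}\phi$. With $\rho_j=|f_j|^2$ and $p_j=\Im(\overline{f_j}\partial_1f_j)$, define
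\[
\mathcal M(t)=\iint b(x_1-y_1)\bigl[p_1(x)\rho_2(y)-\rho_1(x)p_2(y)\bigr]\,dx\,dy .
\]
Clearly $|\mathcal M|\lesssim K\cN(f_1)\cN(f_2)$. Every wave satisfies
\begin{align*}
\partial_t\rho&=-2\nabla\cdot\Im(\bar f\nabla f)+2\Im(\bar fe),\\
\partial_tp&=-2\nabla\cdot\Re(\partial_1\bar f\,\nabla f)+\tfrac12\partial_1\Delta\rho-\tfrac{\nu k}{k+1}\partial_1|f|^q+\Re(\bar e\partial_1f-\bar f\partial_1e).
\end{align*}
The terms involving neither $\nu$ nor $e$ contribute to $\mathcal M'$ the quantity
\[
\iint b'(x_1-y_1)\bigl[2|\partial_1f_1|^2\rho_2+2\rho_1|\partial_1f_2|^2+\partial_1\rho_1\partial_1\rho_2-4p_1p_2\bigr]=2\iint b'(x_1-y_1)|H|^2,
\]
where $H(x,y)=(\partial_{x_1}+\partial_{y_1})\bigl(f_1(x)\overline{f_2(y)}\bigr)$. The terms involving $\nu$ contribute non-negative quantities, because $b'\geq0$. The error $e_1$ contributes
\[
\int2\Omega_1\Re(\overline{e_1}\partial_1f_1)+\partial_1\Omega_1\Re(\overline{f_1}e_1)-2\Omega_2\Im(\overline{f_1}e_1)\,dx,
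\]
with $\Omega_1=\int b(x_1-y_1)\rho_2(y)\,dy$ and $\Omega_2=\int b(x_1-y_1)p_2(y)\,dy$. These weights have spectrum in $\{|\xi|\leq\kappa\}$ and satisfy $K|\Omega_1|+|\partial_1\Omega_1|+|\Omega_2|\lesssim K\cN(f_2)$. Moreover, $\partial_1f_1=Tf_1$ with $\|T\|\lesssim K$. The time integral of this contribution is therefore $O(K\Phi(f_1)\cN(f_2))$. Treating $e_2$ in the same way, we find
\begin{equation}\label{M0}
\iiint\la\kappa(x_1-y_1)\ra^{-2}|H|^2\,dx\,dy\,dt\lesssim\mathcal B .
\end{equation}

Translating a wave does not change $\cN$. By Minkowski's inequality, \eqref{M0} remains true when $H$ is formed from $g_1,g_2$, as we assume from now on. It also holds with any direction in place of the first. Summing over the coordinate directions gives \eqref{M1}, and then \eqref{Bern} in the variable $y$ gives the first bound in \eqref{M2}.

If we instead use \eqref{Bern} in $y_1$ alone, we find that the integral of $|H|^2$ over $\{x_1=y_1\}$ is $O(\lambda\mathcal B)$. For fixed $t$ and $x_1=y_1$, the function $H$ is the kernel of an operator of rank at most two on $L^2(\R^{d-1})$. Its trace is thus at most $\sqrt2$ times its Hilbert--Schmidt norm. Writing $G=g_1\overline{g_2}$, we deduce that
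\[
\iint|\xi_1|^2|\widehat G(t,\xi_1,0)|^2\,d\xi_1\,dt\lesssim\lambda\mathcal B .
\]
Averaging over directions gives the second bound in \eqref{M2}.

Finally, \eqref{M3} follows from \eqref{M2}, since $\delta\|G\|_{L^2}\leq\|\nabla G\|_{L^2}$ and $\|g_2\|_{L^\infty}^2\lesssim\lambda^d\cN(f_2)$.
\end{proof}

Our last definition introduces two norms adapted to a given solution $u$.

\begin{definition}[Weighted norms]
Let $\|f\|_{W(I)}:=\sup_h[\tau_hu,f]$, where the bracket is taken over $I\times\R^d$. We call $g\in L^2(I)$ a \emph{majorant} of $f$ if
\[
\iint_{J\times\R^d}|f||\psi|\,dx\,dt\leq\|g\|_{L^2(J)}\|\psi\|_{W(J)}
\]
for all intervals $J\subseteq I$ and all $\psi$. The infimum of $\|g\|_{L^2(I)}$ over majorants is denoted $\|f\|_{W^*(I)}$.
\end{definition}

An averaging operator $T$ acts on $W$ and on $W^*$ with norm at most $\|T\|$. By the inequalities of H\"older and Minkowski,
\begin{equation}\label{W rules}
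[Tu,f]\leq\|T\|^k\|f\|_W\qtq{and}\Bigl\|G\prod_{j=1}^k|T_ju|\Bigr\|_{W^*}\leq\|G\|_{L^2_{t,x}}\prod_{j=1}^k\|T_j\| ,
\end{equation}
the majorant in the second bound being a multiple of $\|G(t)\|_{L^2_x}$. If each $f_\omega$ has majorant $g_\omega$, then $\int f_\omega\,d\mu(\omega)$ has majorant $(\|\mu\|\int g_\omega^2\,d|\mu|)^{1/2}$. Thus $W^*$ bounds may be summed and superposed.

\section{Proof of Theorem~\ref{T:main}}\label{S:3}

Data in $H^\infty$ lead to global $H^\infty$ solutions, by conservation of energy. It is enough to prove \eqref{main bound} for such solutions on compact time intervals. Indeed, once this is done, the Strichartz inequality and a subdivision of time show that $u_0\mapsto u$ is Lipschitz from $L^2$-bounded subsets of $H^\infty$ into $L^\infty_tL^2_x\cap S(\R)$. The general case then follows by approximation.

Fix such a solution $u$ and a number $M\geq M(u)$. We may assume that $M$ exceeds any given constant depending on $d$. We write
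\[
X\lessapprox Y\qtq{to mean}X\leq M^CY .
\]
We take $\kappa=M^{-B}$, where $B=B(d)$ is large and is chosen last. The exponents implicit in $\lessapprox$ never depend on $B$.

\subsection{Clusters}
Consider $n\leq M^2$ points $\xi_1,\dots,\xi_n\in\R^d$ and a number $R\geq\kappa^{-1}$ such that $|\xi_i-\xi_l|\geq5R$ for $i\neq l$. For $0<s\leq R$, put
\[
v_i^s=P_{\xi_i,s}u,\qquad z^s=u-\sum_iv_i^s,\qquad \cE^s=F(u)-\sum_iF(v_i^s),
\]
and
\[
Z(s)=\|z^s\|_{S}+\|z^s\|_W,\qquad\chi=(\kappa R)^{-1/2}\leq1 .
\]
Note that $F(v_i^s)$ has spectrum within distance $10s$ of $\xi_i$. If $s'\leq s/2$, then $z^s=(1-\sum_iP_{\xi_i,s})z^{s'}$, so each of the two norms in $Z(s)$ is $\lessapprox$ the corresponding norm in $Z(s')$.

We abbreviate $v_i=v_i^1$ and regard it as a wave with $\nu=1$. Its error is
\[
e_i=P_{\xi_i,1}F(u)-F(v_i),
\]
and $\|v_i\|_{L^\infty_{t,x}}\lessapprox1$. We say that an interval $I$ is \emph{controlled} (by these points) if, on $I$,
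\[
\max_i\Phi(v_i)\leq1\qtq{and}Z(\tfrac18)\leq1 .
\]
This property passes to subintervals. It includes no assumption on $\|v_i\|_S$.

\begin{lemma}\label{L:cluster}
On a controlled interval, for averaging operators with $\|T\|,\|T'\|\lessapprox1$, we have
\begin{gather}
\|\nabla(Tv_i\,\overline{T'v_i})\|_{L^2_{t,x}}\lessapprox\kappa^{-\frac12},\qquad[Tv_i,T'v_l]\lessapprox\chi\quad(i\neq l),\label{C1}\\
\|\cE^s\|_{W^*}\lessapprox Z(s)+\chi\qquad\text{if $s\leq\tfrac12$ or $s=1$}.\label{C2}
\end{gather}
\end{lemma}

\begin{proof}
As $\cN(v_i)\leq M+1$, the bounds \eqref{C1} follow from \eqref{M2} and from \eqref{M3} with $K\sim\delta\sim|\xi_i-\xi_l|$. For \eqref{C2}, apply \eqref{W rules} and \eqref{C1} to the pointwise inequality
\[
|\cE^s|\lessapprox\bigl(|u|^{2k}+|z^s|^{2k}\bigr)|z^s|+\sum_{i\neq l}|v_i^s|^{2k}|v_l^s|,
\]
noting that $v_i^s=P_{\xi_i,s}v_i$ when $s\leq\frac12$.
\end{proof}

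\begin{lemma}[Cubes of small mass]\label{L:light}
There exist $\beta_0\in(0,1)$ and an integer $C_0$, depending only on $d$, with the following property. Let $I$ be controlled and let $Q$ be a cube of side $\lambda\leq\kappa$ with $2Q\subset B(\xi_i,1)$. If $\sup_{t\in I}\|\Pi_{2Q}u(t)\|_{L^2}\leq\beta\leq\beta_0$, then
\[
\|\Pi_Qu\|_{S(I)}^q\lessapprox\beta^2\lambda^{-C_0}.
\]
\end{lemma}

\begin{proof}
Write $v=v_i$. For $j\geq0$ let
\[
Q_j=(2-2^{-j})Q,\qquad y_j=\Pi_{Q_j}u=\Pi_{Q_j}v,\qquad Y_j=\|y_j\|_{S(I)}^q .
\]
The distance from $Q_j$ to the complement of $Q_{j+1}$ is $\delta_j=2^{-j-2}\lambda\leq\kappa$. We have
\[
(i\partial_t+\Delta)y_j=\Pi_{Q_j}\bigl[F(v)+\cE^1\bigr].
\]

Fix $j$ and put $\sigma=\delta_j/20$. Regard $F(v)=v\bar vv\cdots v$ as a multilinear expression, with input frequencies $\zeta_1,\dots,\zeta_{2k+1}$ in the spectrum of $v$ and output frequency $\zeta_1-\zeta_2+\dots+\zeta_{2k+1}$. Define $F_{\rm near}(v)$ by inserting the symbol
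\[
\prod_{m=1}^{2k}\varphi\Bigl(\frac{\zeta_m-\zeta_{m+1}}\sigma\Bigr),
\]
and let $F_{\rm far}=F-F_{\rm near}$.

Each factor of this symbol averages over simultaneous translations of two consecutive inputs, against a measure of total variation $O(1)$. On its support, every input frequency lies within $12\sigma<\delta_j$ of the output. Therefore
\begin{equation}\label{near}
\|\Pi_{Q_j}F_{\rm near}(v)\|_{S'(J)}=\|\Pi_{Q_j}F_{\rm near}(y_{j+1})\|_{S'(J)}\lesssim\|y_{j+1}\|_{S(J)}^{q-1}
\end{equation}
for $J\subseteq I$. It is essential that this constant depends on none of $j$, $\lambda$, and $M$.

By telescoping, $F_{\rm far}(v)$ is a superposition, of total variation $O(1)$, of terms of the following kind: a function $(1-P_{0,\sigma})(\tau_hv\,\overline{\tau_{h'}v})$, multiplied by $2k-1$ translates of $v$ or $\bar v$. We bound $k-1$ of these translates in $L^\infty$ and use \eqref{W rules} and \eqref{C1}. Together with \eqref{C2}, this gives
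\begin{equation}\label{far}
\|F_{\rm far}(v)+\cE^1\|_{W^*(I)}\lessapprox\delta_j^{-C}.
\end{equation}

Next, let $\psi$ be a free solution of unit $L^2$ norm with spectrum in $Q_j$. We claim that
\begin{equation}\label{test}
\|\psi\|_{W(J)}\lessapprox\delta_j^{-C}\qtq{whenever}\|y_{j+1}\|_{S(J)}\leq1 .
\end{equation}
Choose an averaging operator $T$ with $\|T\|\lesssim\delta_j^{-d}$ whose symbol is supported in $Q_{j+1}$ and equals one within distance $\delta_j/2$ of $Q_j$. Then
\[
u=z^1+Ty_{j+1}+(1-T)v+\sum_{l\neq i}v_l .
\]
The contributions of the first two terms to $[\tau_hu,\psi]$ are estimated by \eqref{Holder}. The other terms have spectra at distance at least $\delta_j/2$, respectively $\frac12|\xi_i-\xi_l|$, from $Q_j$. They are estimated by \eqref{M3}, since $\cN(\psi)=1$. This proves \eqref{test}.

By \eqref{far}, \eqref{test}, duality, and Lemma~\ref{L:CK}, there is a function $g$ with $\|g\|_{L^2(I)}^2\lessapprox\delta_j^{-C_0}$ that controls the Duhamel integral of $\Pi_{Q_j}[F_{\rm far}(v)+\cE^1]$ on every interval $J$ as in \eqref{test}. Combining this with \eqref{near}, we get on such intervals
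\[
\|y_j\|_{S(J)}\lesssim\beta+\|y_{j+1}\|_{S(J)}^{q-1}+\|g\|_{L^2(J)} .
\]
We can divide $I$ into at most $1+\beta^{-q'}Y_{j+1}+\beta^{-2}\|g\|_{L^2(I)}^2$ intervals on which each of the last two terms is at most $\beta$. Summing $q$-th powers and using $q\geq4$, we obtain
\[
Y_j\leq C\beta^2Y_{j+1}+M^C\beta^2\lambda^{-C_0}2^{C_0j}.
\]
Choose $\beta_0$ so that $C\beta_0^2\leq2^{-C_0-1}$. Since $\sup_jY_j\lesssim\|u\|_{S(I)}^q<\infty$, we may iterate this inequality indefinitely, which gives the stated bound on $Y_0$.
\end{proof}

We now fix the remaining parameters:
\[
m_0=\tfrac12\beta_0^2,\qquad A=C_0+2+q(d+1),\qquad\eta=\kappa^{A+2}.
\]
We assume that $\beta_0$ was taken so small that solutions of mass at most $m_0$ obey $\|u\|_S\leq1$, by the small-data theory.

\subsection{Crossing a gap}

\begin{proposition}\label{P:gap}
Let $\xi_1,\dots,\xi_n$ be as above, with $R\geq\eta^{-1}$. Suppose that $\|z^R\|_{S(I)}\leq\eta^{1/2}$ and that, at some time $t_0\in I$,
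\begin{equation}\label{gap}
\int_{\eta^{1/2}\leq|\xi-\xi_i|\leq2R}|\hat u(t_0,\xi)|^2\,d\xi\leq\frac\eta{m_0}\qquad\text{for every $i$.}
\end{equation}
Then $I$ is controlled.
\end{proposition}

\begin{proof}
The energy of the $i$-th cluster in its own frame is
\[
E_i(t)=\int|(\nabla-\sqrt{-1}\,\xi_i)v_i|^2+\tfrac1{k+1}|v_i|^q\,dx .
\]
By \eqref{gap} and the Gagliardo--Nirenberg inequality, $E_i(t_0)\lessapprox\eta$. Consider the bounds
\begin{equation}\label{boot}
\max_i\Phi(v_i)\leq1,\qquad Z(\tfrac18)\leq\kappa,\qquad\sup_{i,t}E_i(t)\leq\kappa^A .
\end{equation}
The left-hand sides depend continuously on the time interval, because $u$ is smooth. So it suffices to assume \eqref{boot} on a subinterval containing $t_0$ and to improve each bound there by a factor of two. Such a subinterval is controlled, and so Lemmas~\ref{L:cluster} and~\ref{L:light} apply.

Note that $\chi^2\leq\eta/\kappa=\kappa^{A+1}$. We will use the radii
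\[
s_*=2^{-9}\qtq{and}s_0=16^{-A-3}s_* .
\]
They depend only on $d$, so we may assume that $\kappa\leq s_0/8$.

\medskip\noindent\textbf{Step 1: A crude bound outside the cores.}
The region $\{\kappa\leq|\xi-\xi_i|\leq\frac14\}$ meets $O(\kappa^{-d})$ cubes $Q$ from a grid of side $\kappa/(10d)$. Each $2Q$ lies in $\{\kappa/2\leq|\xi-\xi_i|<1\}$. By the energy bound, it carries mass at most $4\kappa^{A-2}$. Lemma~\ref{L:light} and the choice of $A$ then give $\|\Pi_Qu\|_S\lessapprox\kappa^{d+1}$. Summing, we get $\|v_i^{1/8}-v_i^\kappa\|_S\lessapprox\kappa$, and hence
\begin{equation}\label{crude}
\|z^\kappa\|_S\lessapprox\kappa .
\end{equation}
Consequently, for any function $f$,
\begin{equation}\label{W split}
\|f\|_W\lessapprox\kappa\|f\|_S+\max_i\sup_h\,[\tau_hv_i^\kappa,f].
\end{equation}
Apply this with $f=v_l^{1/8}-v_l^{s_0}$, whose spectrum is at distance at least $s_0/2$ from that of every $v_i^\kappa$. By \eqref{M3}, we get $\|f\|_W\lessapprox\kappa^{-1/2}$. Together with \eqref{boot} and \eqref{crude}, this yields
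\begin{equation}\label{base}
Z(s_0)\lessapprox\kappa^{-1/2}.
\end{equation}

\medskip\noindent\textbf{Step 2: Decay away from the cores.}
Let $16s_0\leq s\leq s_*$, and let $f$ be a wave with $\nu=0$ whose spectrum is at distance at least $s$ from every $\xi_i$. For a fixed $i$, write
\[
f=\sum_Kf_K,\qquad f_K=(P_{\xi_i,2K}-P_{\xi_i,K})f,\qquad K=\tfrac s2,\,s,\,2s,\dots
\]
Using \eqref{M3} with $\lambda=2\kappa$, $\delta=K/2$, and a common ball of radius $O(K)$, we find
\begin{equation}\label{shell}
[\tau_hv_i^\kappa,f]\lessapprox\sum_K\Bigl(\frac\kappa K\Bigr)^{\frac12}\Bigl(\|f_K(t_0)\|_{L^2}+\Phi(f)^{\frac12}\Bigr),
\end{equation}
where we also used \eqref{N}. In particular, free solutions $\psi$ with such a spectrum obey
\begin{equation}\label{free}
\|\psi\|_W\lessapprox\kappa^{1/2}\|\psi(t_0)\|_{L^2}.
\end{equation}

Since $F(v_i^{s/16})$ has spectrum in $B(\xi_i,s)$,
\begin{align*}
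(i\partial_t+\Delta)z^s&=\Bigl(1-\sum_lP_{\xi_l,s}\Bigr)\cE^{s/16},\\
(i\partial_t+\Delta)(z^s-z^R)&=\sum_l(P_{\xi_l,R}-P_{\xi_l,s})\cE^{s/16}.
\end{align*}
By \eqref{gap}, the function $z^s-z^R$ has $L^2$ norm $\lessapprox\eta^{1/2}$ at time $t_0$. Thus the second equation, \eqref{C2}, \eqref{free}, and Lemma~\ref{L:CK} give
\[
\|z^s\|_S\lessapprox\eta^{1/2}+\kappa^{1/2}\bigl(Z(\tfrac s{16})+\chi\bigr).
\]
The first equation and \eqref{C2} give
\[
\Phi(z^s)\lessapprox\|\cE^{s/16}\|_{W^*}\|z^s\|_W\lessapprox\bigl(Z(\tfrac s{16})+\chi\bigr)^2 .
\]
Now take $f=z^s$ in \eqref{W split} and \eqref{shell}. The data terms in \eqref{shell} sum to $\lessapprox\eta^{1/2}$: we use \eqref{gap} when $K\leq R/2$, and the mass bound together with $R\geq\eta^{-1}$ otherwise. As $\kappa^{1/2}\chi\leq\eta^{1/2}$, we arrive at
\[
Z(s)\lessapprox\eta^{1/2}+\kappa^{1/2}Z(\tfrac s{16}).
\]
Iterating this $A+3$ times and using \eqref{base}, we conclude that
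\begin{equation}\label{sharp}
Z(s_*)\lessapprox\eta^{1/2}.
\end{equation}
Hence $Z(\frac18)\lessapprox\eta^{1/2}$, which improves the second bound in \eqref{boot}.

\medskip\noindent\textbf{Step 3: The error in each cluster.}
Fix $i$ and write $v=v_i$ and $e=e_i$. We claim that
\begin{equation}\label{flux}
\Bigl|\iint\Omega\,e\,\overline{\tau_hv}\,dx\,dt\Bigr|\lessapprox Z(s_*)^2+\chi^2\lessapprox\kappa^{A+1}
\end{equation}
for all $h$ and all $\Omega$ with $|\Omega|\leq1$ and spectrum in $\{|\xi|\leq8s_*\}$. This will improve the first bound in \eqref{boot}.

As $F(v_i^{1/16})$ has spectrum in $B(\xi_i,1)$,
\[
e=P_{\xi_i,1}\bigl[F(u)-F(v_i^{1/16})\bigr]-\bigl[F(v)-F(v_i^{1/16})\bigr].
\]
Expanding the differences expresses the integral in \eqref{flux} as a superposition, of total variation $O(1)$, of integrals
\[
\iint\Omega\,T_1u\,\overline{T_2u}\cdots T_{2k+1}u\,\overline{T_{2k+2}u}\,dx\,dt,\qquad\|T_m\|\lesssim1 .
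\]
For every $l$, the symbol of some $T_m$ vanishes on $B(\xi_l,\frac1{16})$. When $l=i$, this comes from the difference $u-v_i^{1/16}$ or $v-v_i^{1/16}$. When $l\neq i$, it comes from $\tau_hv$.

In every factor we substitute $u=z^{s_*}+\sum_lv_l^{s_*}$. Suppose that at least $2k+1$ factors of a resulting term come from the same cluster $l$. Then only frequencies within $18s_*<\frac1{16}$ of $\xi_l$ can contribute in the remaining factor, and so the term vanishes.

In every other term, at least two factors lie outside any given cluster. At each point of spacetime, consider the factor $f$ of largest modulus. If it comes from $z^{s_*}$, the product is at most $|f|^{2k+2}$. If it comes from cluster $l$, the product is at most $|f|^{2k}(|f'|^2+|f''|^2)$, where $f',f''$ are two factors that do not come from this cluster. By \eqref{W rules} and \eqref{C1}, each of these expressions has integral $\lessapprox Z(s_*)^2+\chi^2$. This proves \eqref{flux}.

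It remains to estimate the energy. After a Galilean boost, we may take $\xi_i=0$. Then
\[
E_i'(t)=2\Im\int e\,\overline{\bigl(-\Delta v+F(v)\bigr)}\,dx .
\]
We have $\Delta v=Tv$ with $\|T\|\lesssim1$. We also have
\begin{equation}\label{F split}
F(v)=|v_i^{s_*}|^{2k}v+\mathcal R\qtq{with}\|\mathcal R\|_W\lessapprox Z(s_*),
\end{equation}
because $|\mathcal R|\lessapprox|v-v_i^{s_*}|=|P_{\xi_i,1}z^{s_*}|$. The weight $|v_i^{s_*}|^{2k}$ is $\lessapprox1$ and has spectrum in $\{|\xi|\leq8s_*\}$. So \eqref{flux} bounds the integral of $E_i'$ over any subinterval, except for the contribution of $\mathcal R$. For this last term, we use \eqref{F split} and
\[
\|e\|_{W^*}=\bigl\|P_{\xi_i,1}\cE^{s_*}-F(v)+F(v_i^{s_*})\bigr\|_{W^*}\lessapprox Z(s_*)+\chi .
\]
Altogether, $E_i(t)\lessapprox\kappa^{A+1}$. Choosing $B$ large improves the last bound in \eqref{boot} and completes the proof.
\end{proof}

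\subsection{Passing to a smaller scale}

\begin{definition}[Reduced intervals]
An interval $I$ is \emph{$r$-reduced} if there is a finite, possibly empty, set $\Xi\subset\R^d$ such that:
\begin{enumerate}
\item[(i)] $\int_{B(\xi,r)}|\hat u(t)|^2\geq m_0$ for all $\xi\in\Xi$ and $t\in I$;
\item[(ii)] $u=u^\sharp+u^\flat$ on $I$, where $u^\sharp$ has spectrum in $\bigcup_{\xi\in\Xi}B(\xi,r)$ and $\|u^\flat\|_{S(I)}\leq\eta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L:split}
Let $0<r\leq\eta$. Every controlled interval is the union of at most $r^{-C}$ intervals that are $r$-reduced.
\end{lemma}

\begin{proof}
Let $\lambda=r/(3d)$ and consider the cubes $Q$ from a grid of side $\lambda$ that meet some $B(\xi_i,\frac14)$. There are at most $\lambda^{-C}$ of them. (Powers of $M$, $\kappa^{-1}$, and $\eta^{-1}$ will be absorbed into $\lambda^{-C}$.) For each one, choose a bump function $\psi_Q$ adapted to $Q$ with $1_{2Q}\leq\psi_Q\leq1_{3Q}$. Writing $v=v_i$ for the relevant cluster, we set
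\[
m_Q(t):=\int\psi_Q|\hat u(t)|^2\,d\xi=\iint\tau_hv\,\bar v\,dx\,d\mu_Q(h),\qtq{where}\int\la h\ra\,d|\mu_Q|\lesssim\lambda^{-1}.
\]
With $V=|v|^{2k}$, the equation for $v$ gives
\[
\Bigl|\frac d{dt}\int\tau_hv\,\bar v\,dx\Bigr|\leq\Bigl|\int(\tau_hV-V)\,\tau_hv\,\bar v\,dx\Bigr|+\sum_\pm\Bigl|\int e_i\,\overline{\tau_{\pm h}v}\,dx\Bigr| .
\]
The last sum has time integral at most $2\Phi(v)$. When $d=2$, the first term on the right is
\begin{equation}\label{cube flux}
\lesssim|h|\,\bigl\||\nabla|^{\frac{3-d}2}|v|^2\bigr\|_{L^2_x}\bigl\||\nabla|^{\frac{3-d}2}(\tau_hv\,\bar v)\bigr\|_{L^2_x}.
\end{equation}
When $d=1$, it is $\lesssim|h|\,\|\partial_x|v|^2\|_{L^2}\||v|^2\|_{L^4}^2\lesssim|h|M\|\partial_x|v|^2\|_{L^2}^2$, by the Gagliardo--Nirenberg inequality. In either case, \eqref{M2} shows that $m_Q$ has total variation at most $\lambda^{-C}$.

We may therefore cut the interval into at most $\lambda^{-C}$ pieces on each of which every $m_Q$ oscillates by at most $m_0$. Fix one such piece $J$. Call $Q$ \emph{heavy} if $\max_Jm_Q>2m_0$; in this case $m_Q\geq m_0$ throughout $J$. Let $\Xi$ be the set of centers of the heavy cubes. Then (i) holds on $J$. Define
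\[
u^\sharp=\sum_i\sum_{Q\text{ heavy}}P_{\xi_i,1/8}\Pi_Qu,\qquad
u^\flat=z^{1/8}+\sum_i\sum_{Q\text{ not heavy}}P_{\xi_i,1/8}\Pi_Qu .
\]
Lemma~\ref{L:light} applies, with $\beta=\beta_0$, to each cube that is not heavy. Thus $\|u^\flat\|_{S(J)}\leq\lambda^{-C}$, and a further subdivision of $J$ into at most $\lambda^{-C}$ pieces achieves (ii).
\end{proof}

\subsection{The iteration}
To measure progress, we use the mass of the pairs of frequencies whose distance lies in a given range:
\[
\pi_t(a,b)=\iint_{a<|\xi-\zeta|\leq b}|\hat u(t,\xi)|^2|\hat u(t,\zeta)|^2\,d\xi\,d\zeta .
\]
For each $t$, the sum of these quantities over disjoint ranges is at most $M^2$. Let
\[
L=\eta^{-2},\qquad D=\lceil M^2/\eta\rceil,\qquad\Lambda=L^D .
\]

\begin{proposition}\label{P:iterate}
Let $I$ be a compact $r$-reduced interval with $\|u\|_{S(I)}>\eta$. Then there is $0<r'<r$ such that $I$ is the union of at most $\Lambda^C$ intervals that are $r'$-reduced, and
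\begin{equation}\label{progress}
\pi_t(\Lambda r',\Lambda r)>\eta\qquad\text{for every $t\in I$}.
\end{equation}
\end{proposition}

\begin{proof}
The set $\Xi$ is not empty, since $\|u\|_{S(I)}>\eta$. Pick any time $t_1\in I$. By the pigeonhole principle, there is $b=L^jr$ with $1\leq j\leq D$ and $\pi_{t_1}(b/L,b)\leq\eta$. We extend this gap downward as far as possible:
\[
a_*=\inf\{a>0:\ \pi_t(a,b)\leq\eta\text{ for some }t\in I\}.
\]
By (i), we have $\pi_t(0,b)\geq m_0^2>2\eta$ on $I$. On the other hand, $\pi_t(0,a)\to0$ as $a\to0$, uniformly on the compact interval $I$. Hence $a_*>0$. Choose $a<2a_*$ with $a\leq b/L$, and $t_0\in I$, so that $\pi_{t_0}(a,b)\leq\eta$. By the definition of $a_*$, the bound \eqref{progress} holds with $r'=a/(2\Lambda)$.

Next we locate the clusters at time $t_0$. For each $\xi\in\Xi$, averaging over $B(\xi,r)$ against $|\hat u(t_0)|^2$ produces a point $\xi'\in B(\xi,r)$ with
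\begin{equation}\label{annulus}
\int_{a<|\zeta-\xi'|\leq b}|\hat u(t_0,\zeta)|^2\,d\zeta\leq\eta/m_0 .
\end{equation}
As $B(\xi,r)\subset B(\xi',b)$, the ball $B(\xi',a)$ has mass at least $m_0/2$, which exceeds $\eta/m_0$. Thus two such points are either within $2a$ of each other or more than $b-a$ apart.

Let $\xi_1,\dots,\xi_n$ be a maximal $b/2$-separated subset of these points. Then $n\leq2M/m_0\leq M^2$, and $u^\sharp$ has spectrum in $\bigcup_iB(\xi_i,b/10)$.

Rescale the solution so that $a=\eta^{1/2}$, and put $R=b/10\geq L\eta^{1/2}/10\geq\eta^{-1}$. Then \eqref{annulus} implies \eqref{gap}, while
\[
\|z^R\|_{S(I)}=\Bigl\|\Bigl(1-\sum_iP_{\xi_i,R}\Bigr)u^\flat\Bigr\|_{S(I)}\lesssim M^2\eta ,
\]
which is less than $\eta^{1/2}$ when $B$ is large. By Proposition~\ref{P:gap}, the interval is controlled. In the new units $r'=\eta^{1/2}/(2\Lambda)\geq\Lambda^{-2}$, so Lemma~\ref{L:split} provides the required subdivision.
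\end{proof}

We can now finish the proof of Theorem~\ref{T:main}. We may assume that $M(u)>m_0$. Any compact interval $I$ is then $r_0$-reduced with $\Xi=\{0\}$, provided $r_0$ is large enough; the value of $r_0$ plays no role.

Apply Proposition~\ref{P:iterate} to $I$, then to each of the resulting intervals, and so on. We stop at any interval on which $\|u\|_S\leq\eta$. Suppose that some interval were produced by $D$ successive subdivisions, with radii $r_0>r_1>\dots>r_D$. At any time $t$ in this interval, \eqref{progress} would give
\[
M^2\geq\sum_{j=1}^D\pi_t(\Lambda r_j,\Lambda r_{j-1})>D\eta\geq M^2,
\]
which is impossible. So the process ends with at most $\Lambda^{CD}$ intervals, and
\[
\|u\|_{S(I)}^q\leq\Lambda^{CD}=\exp\bigl\{2CD^2\log(1/\eta)\bigr\}.
\]
Since $D$ and $1/\eta$ are bounded by fixed powers of $M$, this proves \eqref{main bound}.\qed

\section{Proof of Theorem~\ref{T:decay}}\label{S:4}

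We follow the constants through the argument of \cite{FKVZ}, allowing them to depend on $r$. It suffices to consider positive times. Let
\[
\sigma=d(\tfrac12-\tfrac1r),\qquad p=\tfrac1{1-\sigma},\qquad a(s)=\|u(s)\|_{L^{2kr/(r-2)}_x}^{2k},\qquad\Gamma=2+M(u_0)+\|u\|_{S(\R)} .
\]
Lemmas~2.4 and~2.5 of \cite{FKVZ} show that $a$ belongs to the Lorentz space $L^{p,1}(\R)$. Their proofs consist of two applications of Strichartz estimates, each on a number of intervals that is polynomial in the norms already controlled. Thus $\|a\|_{L^{p,1}}\lesssim\Gamma^{C_r}$.

Let $X(T)=\sup_{0<t<T}t^\sigma\|u(t)\|_{L^r}$, which is finite by \eqref{disp}. The Duhamel formula, the linear dispersive estimate, and the inequality $t^\sigma\leq s^\sigma+(t-s)^\sigma$ give
\[
t^\sigma\|u(t)\|_{L^r}\lesssim\|u_0\|_{L^{r'}}+\int_0^t\bigl[s^{-\sigma}+(t-s)^{-\sigma}\bigr]a(s)\,s^\sigma\|u(s)\|_{L^r}\,ds .
\]
The function in square brackets is bounded in $L^{p',\infty}$.

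Since $\|a\|_{L^{p,1}}\sim\int_0^\infty|\{a>\lambda\}|^{1/p}\,d\lambda$, Minkowski's inequality shows that $\sum_j\|a1_{I_j}\|_{L^{p,1}}^p\lesssim\|a\|_{L^{p,1}}^p$ for disjoint intervals $I_j$. We may therefore divide $[0,\infty)$ into $O(\Gamma^{C_r})$ intervals $[T_{j-1},T_j)$ on each of which the $L^{p,1}$ norm of $a$ is small enough to be absorbed. With $X(T_0)=0$, this yields
\[
X(T_j)\lesssim\|u_0\|_{L^{r'}}+\Gamma^{C_r}X(T_{j-1}).
\]
Hence $X(\infty)\leq\exp(\Gamma^{C_r})\|u_0\|_{L^{r'}}$ for a larger $C_r$, and the claim follows from \eqref{main bound}.\qed

\section{Proof of Theorem~\ref{T:Hartree}}\label{S:5}

Let $d\geq3$ and $w(x)=|x|^{-2}$. We repeat Sections~\ref{S:2} and~\ref{S:3} with $k=1$, $q=4$, and
\begin{gather*}
F(u)=(w*|u|^2)u,\qquad S=L^4_tL^{\frac{2d}{d-1}}_x,\\
[f,g]^2=\iiint w(x-y)|f(t,x)|^2|g(t,y)|^2\,dx\,dy\,dt .
\end{gather*}
The norms $W$ and $W^*$ are defined through this bracket, which is symmetric. The Hardy--Littlewood--Sobolev inequality gives \eqref{Holder}, as well as
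\begin{equation}\label{H trilinear}
\|(w*(f_1\overline{f_2}))f_3\|_{S'}\lesssim\|f_1\|_S\|f_2\|_S\|f_3\|_S .
\end{equation}
The potential energy is now $\frac12\int(w*|v|^2)|v|^2$, which is $O(\|v\|_{L^2}^2\|\nabla v\|_{L^2}^2)$ by Hardy's inequality.

As before, $H^\infty$ solutions are global and it suffices to bound them in $S$. Existence, uniqueness, and scattering for $L^2$ data then follow from \eqref{H trilinear} and the Strichartz inequality. All statements about spectra are unchanged, since convolution with $w$ is a Fourier multiplier. The form of $F$ entered at five further places, which we now take in turn.

We will use two elementary facts. First, by Cauchy--Schwarz,
\begin{equation}\label{H pairing}
\iint\bigl(w*|f_1f_2|\bigr)|f_3f_4|\,dx\,dt\leq\min\bigl\{[f_1,f_3][f_2,f_4],\ [f_2,f_3][f_1,f_4]\bigr\}.
\end{equation}
Second, if $v$ has spectrum in a ball of radius two, then \eqref{Bern} gives
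\begin{equation}\label{H Bern}
|v|^2\lesssim w*|v|^2\lesssim\|v\|_{L^2_x}^2 .
\end{equation}

\medskip\noindent\textbf{1. Lemma~\ref{L:Mor}.}
The nonlinearity of $f_1$ contributes to $\mathcal M'$ the quantity
\[
-\int\Omega_1\rho_1\,\partial_1(w*\rho_1)\,dx=\iint\bigl(\Omega_1(x_1)-\Omega_1(y_1)\bigr)\frac{x_1-y_1}{|x-y|^4}\,\rho_1(x)\rho_1(y)\,dx\,dy .
\]
This is non-negative because $\Omega_1$ is non-decreasing, and the same holds for $f_2$. The rest of the proof of \eqref{M1} and \eqref{M2} is valid in every dimension.

We have $w*(\lambda^d\la\lambda\,\cdot\ra^{-d-3})\lesssim\lambda^2\la\lambda\,\cdot\ra^{-2}$. Thus \eqref{M1} and \eqref{Bern} also give
\begin{equation}\label{H Mor}
\int w(h)\,\|\nabla(g_1\overline{\tau_hg_2})\|_{L^2_{t,x}}^2\,dh\lesssim\lambda^2\mathcal B .
\end{equation}
Since $[g_2,g_1]^2=\int w(h)\|g_1\overline{\tau_hg_2}\|_{L^2_{t,x}}^2\,dh$, this implies \eqref{M3}.

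\medskip\noindent\textbf{2. Lemma~\ref{L:cluster}.}
The first bound in \eqref{W rules} is unchanged. By \eqref{H pairing}, the second is replaced by
\begin{equation}\label{H rule}
\bigl\|\bigl(w*|f\,Tu|\bigr)f'\bigr\|_{W^*}\leq\|T\|\,[f,f'].
\end{equation}
Expand $\cE^s$ into terms $(w*(f_1\overline{f_2}))f_3$, where each $f_m$ is $z^s$ or one of the $v_l^s$. The three factors are not all the same $v_l^s$. So one of the pairs $(f_1,f_3)$ and $(f_2,f_3)$ either contains $z^s$ or involves two different clusters. Applying \eqref{H rule} to that pair proves \eqref{C2}.

\medskip\noindent\textbf{3. Lemma~\ref{L:light}.}
We define $F_{\rm near}$ by the same symbol, with $\zeta_1,\zeta_2$ the frequencies inside the convolution. Then \eqref{near} follows from \eqref{H trilinear}. The remainder $F_{\rm far}(v)$ is the sum of
\[
\int w(h)\,\tau_hv\,(1-P_{0,\sigma})(v\,\overline{\tau_hv})\,dh
\]
and a superposition, of total variation $O(1)$, of the functions
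\[
\bigl(w*(1-P_{0,\sigma})(v\,\overline{\tau_hv})\bigr)\tau_hv .
\]
The former has $W^*$ norm $\lessapprox\sigma^{-1}\kappa^{-1/2}$, by Cauchy--Schwarz and \eqref{H Mor}. For the latter, we use $\hat w=c|\xi|^{2-d}$ to get
\[
\|w*(1-P_{0,\sigma})G\|_{L^2_x}\lesssim\sigma^{1-d}\|\nabla G\|_{L^2_x}.
\]
Moreover, $\|\psi\,\tau_hv\|_{L^2_{t,x}}\lesssim\|\psi\|_W$ on any interval, by \eqref{H Bern}. With \eqref{C1}, this proves \eqref{far}.

\medskip\noindent\textbf{4. Step 3 of Proposition~\ref{P:gap}.}
In the proof of \eqref{flux}, the terms now have the form $\iint\Omega\,(w*(f_1\overline{f_2}))f_3\overline{f_4}$. Those with three factors from one cluster vanish as before.

Call a pair of factors \emph{bad} if both come from the same cluster. Each pair in the first pairing of \eqref{H pairing} shares a factor with each pair in the second. So if both pairings contained a bad pair, three factors would come from one cluster. In every surviving term, one of the pairings thus has no bad pair, and it gives the bound $\lessapprox(Z(s_*)+\chi)^2$. This proves \eqref{flux}.

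In \eqref{F split} we use the weight $w*|v_i^{s_*}|^2$, which is $\lessapprox1$ by \eqref{H Bern}. With $y=v-v_i^{s_*}$, Cauchy--Schwarz and \eqref{H Bern} give
\[
|\mathcal R|^2\lessapprox(w*|y|^2)|v|^2\lessapprox|v|^2\qtq{and}w*|\tau_hu|^2\lessapprox1+w*|\tau_hz^{s_*}|^2 .
\]
Therefore $\|\mathcal R\|_W\lessapprox[v,y]+\sup_h[v,\tau_hz^{s_*}]\lessapprox Z(s_*)$, as required. The bound on $\|e\|_{W^*}$ follows from \eqref{C2} and \eqref{H rule}.

\medskip\noindent\textbf{5. Lemma~\ref{L:split}.}
With $V=w*|v|^2$, the estimate \eqref{cube flux} holds as written, by Plancherel's theorem and the identity $\hat w=c|\xi|^{2-d}$.

\medskip
The remainder of Section~\ref{S:3} applies without change, and Theorem~\ref{T:Hartree} follows.\qed

\end{document}
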